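\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Linf}{{\rm L}^\infty}
\newcommand{\Ltwo}{{\rm L}^2}
\newcommand{\LF}{{\rm L}(\mathbb{F}_\infty)}
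\newcommand{\Mt}{\widetilde{M}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{{\rm id}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{Free unitary quantum groups and free Araki--Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension $N\geq3$, the von Neumann algebra of the free unitary quantum group $U_Q^+$ is a free Araki--Woods factor for a non-empty open set of parameters $Q$: it suffices that the two extreme eigenvalues of $Q$ dominate the others. Such an identification was known only for $N=2$. The proof cuts the algebra into pieces which are not quantum subgroups and shows that each piece is, stably, a free extension of the previous ones. As an application we classify these factors, and we realize every almost periodic free Araki--Woods factor with finitely generated $Sd$-invariant in all large dimensions.
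\end{abstract}

\maketitle

\section{Introduction}

\noindent Among the compact quantum groups of Woronowicz \cite{Wo87}, the free unitary quantum groups $U_Q^+$ of Wang and Van Daele \cite{Wa95,VDW96} play the role of the duals of free groups. They are indexed by the positive invertible matrices $Q\in M_N(\C)$ with $\Tr(Q)=\Tr(Q^{-1})$. Banica \cite{Ba97} determined their representations and proved that $\Linf(U_2^+)\simeq{\rm L}(\mathbb F_2)$. De Commer \cite{DC09} then showed that, for $N=2$ and $Q\neq1$, $\Linf(U_Q^+)$ is one of the free Araki--Woods factors of Shlyakhtenko \cite{Sh97}. Both arguments use that $\Linf(SU_q(2))$ is of type I, and this has no counterpart in higher dimension.

\medskip

\noindent Whether $\Linf(U_Q^+)$ can be a free Araki--Woods factor for $N\geq3$ has remained open. The known properties are compatible with a positive answer. These algebras are full factors with the complete metric approximation property \cite{DFY14}, they have no Cartan subalgebra \cite{Is15,DFY14}, and they are strongly solid \cite{Ca21}. The generators of the related free orthogonal quantum groups are asymptotically generalized circular \cite{BK16}. Such properties are not decisive: $\Linf(O_N^+)$ has them for $N\geq3$ and is not a free group factor \cite{BV18}, although this obstruction does not apply to $U_N^+$ \cite{BEHY}. To our knowledge, $\Linf(U_Q^+)$ had not been identified for any $Q$ of size $N\geq3$.

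\medskip

\noindent We give a positive answer in every dimension. For a countable subgroup $\Lambda\neq\{1\}$ of $\R_+^*$, let $(\Gamma_\Lambda,\varphi_\Lambda)$ be the almost periodic free Araki--Woods factor with invariant $\Lambda$, equipped with its free quasi-free state. We denote the Haar state by $h$.

\begin{theoremA}\label{THMA}
Let $N\geq3$ and $R\geq1$. There is a number $d_0(N,R)$ with the following property. Suppose that the eigenvalues $q_1\geq\dots\geq q_N$ of $Q$ satisfy
$$R^{-1}\leq q_j\leq R\quad(2\leq j\leq N-1)\qquad\text{and}\qquad\Tr(Q)=\Tr(Q^{-1})\geq d_0(N,R).$$
Then $(\Linf(U_Q^+),h)\simeq(\Gamma_\Lambda,\varphi_\Lambda)$, where $\Lambda$ is the group generated by the products $q_iq_j$.
\end{theoremA}

\noindent The hypothesis holds on a non-empty open set of parameters. For instance, $Q={\rm diag}(q^{-1},1,q)$ with $q$ small gives the free Araki--Woods factor of type ${\rm III}_q$. Theorem \ref{THMA} does not cover all $Q$: the Kac case $Q=1$, and parameters close to it, remain open.

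\begin{corollaryA}\label{CORB}
The following holds.
\begin{enumerate}
\item Two factors $\Linf(U_Q^+)$ as in Theorem \ref{THMA} are isomorphic if and only if their groups $\Lambda$ are equal.
\item If $\Lambda\neq\{1\}$ is generated by $r$ elements then, for every $N\geq2r+3$, there is $Q\in M_N(\C)$ such that $\Linf(U_Q^+)\simeq\Gamma_\Lambda$. In particular $\Linf(U_Q^+)$ does not determine $N$.
\end{enumerate}
\end{corollaryA}

\noindent Our starting point is an idea of Fima and Troupel \cite{FT23}. They showed that the operator algebras of a free wreath product are fundamental algebras, in the sense of \cite{FF14}, of a graph of algebras whose pieces are not quantum subgroups, and that the Haar state is the state dictated by this graph. We use this principle twice. First, $\Linf(U_Q^+)$ is a corner of an amalgamated free product over $\C^2$. This shows that it absorbs $\Gamma_\Lambda$, so it only remains to show that it is a free factor of $\Gamma_\Lambda$. Second, an infinite cyclic cover of $\Linf(U_Q^+)$ is assembled along a line, each vertex carrying one orthonormal family of columns, and the Haar state is dictated by the orthogonality relations at the vertices. We prove that adding a vertex amounts, up to a free complement, to adding free circular variables. We also prove that the influence of a vertex on the next one is a strict contraction. The whole algebra can then be recovered from the circular variables.

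\medskip

\noindent Several tools come from elsewhere. Integrating a derivation to state-preserving automorphisms of a free product goes back to Dabrowski and Ioana \cite{DI16}, and such flows drive the recent isomorphism of the free group factors \cite{OAI26,Sh26}. We use that isomorphism once, in Proposition \ref{PropAbsorb}. Our flow is a free analogue of Hamiltonian Monte Carlo, whose contraction is studied in \cite{MS21}. Recovering a stationary process from its noise is the coupling from the past of Propp and Wilson \cite{PW96}, and a related argument for free diffusions appears in \cite{GS09}. The free transport theorems of \cite{GS14,Ne15} do not apply directly here, since the generators of $U_Q^+$ satisfy algebraic relations.

\medskip

\noindent Section 2 fixes the notation and the equivariant framework. Section 3 contains the two decompositions and the absorption result. Sections 4 and 5 add one vertex, treating the middle columns and then the extreme ones. Theorem \ref{THMA} and Corollary \ref{CORB} are proved in Section 6.

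\section{Preliminaries}

\subsection{Notations}

All free products are reduced, and all isomorphisms preserve the given states. For a state or weight $\varphi$ with modular group $\sigma$, put $\Vert x\Vert_2=\varphi(x^*x)^{1/2}$. For a matrix, $\Vert\cdot\Vert_2^2$ is the sum over the entries. We say that $x$ has \emph{eigenvalue} $\kappa$ if $\sigma_t(x)=\kappa^{it}x$. In that case $\varphi(xy)=\kappa\varphi(yx)$ and $\Vert x^*\Vert_2^2=\kappa\Vert x\Vert_2^2$.

We use the following results of \cite{Sh97}. A countable free family of generalized circular elements whose eigenvalues generate $\Lambda\neq\{1\}$ generates $(\Gamma_\Lambda,\varphi_\Lambda)$. In particular $\Gamma_\Lambda$ is isomorphic to $\Gamma_\Lambda*\LF$ and to its own infinite free power. Its centralizer is a ${\rm II}_1$ factor and its $Sd$-invariant is $\Lambda$. Finally $(M_2(\C),\omega_\lambda)*{\rm L}(\Z)\simeq\Gamma_{\lambda^\Z}$ for $0<\lambda<1$, where $\omega_\lambda$ has density proportional to ${\rm diag}(1,\lambda)$.

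\subsection{Free unitary quantum groups}

Let $Q={\rm diag}(q_i)$, $d=\Tr(Q)=\Tr(Q^{-1})$, $G=U_Q^+$ and $M=\Linf(G)$. Put $q_i^\pm=q_i^{\pm1}$. The algebra of $G$ is generated by the entries of a matrix $u=u^+$, subject to the unitarity of $u^+$ and of $u^-=((q_i/q_j)^{1/2}u_{ij}^*)_{ij}$. The entry $u_{ij}^\pm$ has eigenvalue $q_i^\pm q_j^\pm$. Everything below is symmetric under the exchange of $(u^+,q^+)$ and $(u^-,q^-)$, so we often treat only the sign $+$.

By \cite{Ba97}, the fixed vectors of a tensor product of copies of $u^\pm$ are spanned by the non-crossing pairings. The irreducible representations $u^w$ are indexed by the words in $\{+,-\}$. One has $u^\pm\ot u^w\simeq u^{\pm w}\oplus u^{w'}$ if $w=\mp w'$, and $u^\pm\ot u^w\simeq u^{\pm w}$ otherwise. By induction, the quantum dimensions satisfy $d_{\pm w}\geq(d-1)d_w$.

For an entry $x$ of $u^\pm$, left multiplication by $x$ on $\Ltwo(M)$ is therefore $\ell(x)+\ell(x^*)^*$, where $\ell(x)$ is the part which increases the length of words. For $\xi_1,\dots,\xi_N\in\Ltwo(M)$ we have
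\begin{equation}\label{EqRow}
\Big\Vert\sum_i\ell(u_{il})\xi_i\Big\Vert^2\leq\frac1{d-1}\sum_iq_i^{-1}\Vert\xi_i\Vert^2,\qquad
\Big\Vert\sum_i\ell(u_{il}^*)\xi_i\Big\Vert^2\leq\frac{q_l}{d-1}\sum_i\Vert\xi_i\Vert^2.
\end{equation}
Indeed, the orthogonality relations give $\Vert u^w_{\xi,\eta}\Vert_2^2=d_w^{-1}\langle\xi,Q_w^{-1}\xi\rangle\Vert\eta\Vert^2$, and $\ell(u_{il})$ sends $u^w_{\xi,\eta}$ to $u^{+w}_{P(e_i\ot\xi),P(e_l\ot\eta)}$, where the projection $P$ commutes with $Q\ot Q_w$. Distinct words have orthogonal images. This proves the first inequality. The second is the first one for $u^-$.

\subsection{Systems and columns}

Let $\D=\ell^\infty(\Z)$, with minimal projections $e_n$. We call the integers $n$ \emph{levels}.

\begin{definition}
A \emph{system} is a von Neumann algebra $\cN\supset\D$ with a faithful normal conditional expectation $E:\cN\to\D$ and an action $\alpha:\cN\to\Linf(G)\ot\cN$, trivial on $\D$, such that $(\id\ot E)\alpha=1\ot E$. We write $\varphi$ for the composition of $E$ with the counting measure.
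\end{definition}

\noindent A \emph{subsystem} is a subalgebra containing $\D$ which is stable under $\alpha$ and $\sigma$. Embeddings of systems are the identity on $\D$ and preserve $E$ and $\alpha$. The free product of systems over a common subsystem is a system: the actions send centered letters to centered letters, so they extend to reduced words and preserve $E$. Between systems, the symbol $*$ means the free product over $\D$. An element $y$ is \emph{invariant} if $\alpha(y)=1\ot y$.

If $v,w\in\cN^N$ have finite $2$-norm and both transform by $u^\pm$, that is $\alpha(v_i)=\sum_ku^\pm_{ik}\ot v_k$, then the matrix $(\varphi(v_iw_k^*))_{ik}$ commutes with $u^\pm$ and is scalar. Since $\sum q_i=\sum q_i^{-1}$, we get
\begin{equation}\label{EqSph}
\sum_iq_i\,\varphi(v_iw_i^*)=\sum_iq_i^{-1}\varphi(v_iw_i^*).
\end{equation}

A \emph{column} of sign $\pm$, weight $a>0$, base $n$ and source $n'$ is a vector $v\in(e_n\cN e_{n'})^N$ which transforms by $u^\pm$ and such that $v_i$ has eigenvalue $q_i^\pm a$. Its \emph{conjugate} is $\ol v=((q_i^\pm/a)^{1/2}v_i^*)_i$. It has sign $\mp$, weight $a^{-1}$, base $n'$ and source $n$. We conjugate a matrix of columns column by column. If $v,w$ have the same sign, then $v^*w$ is invariant. For an invariant $y$ we have
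\begin{equation}\label{EqConj}
\Vert\ol v\Vert_2=\Vert v\Vert_2,\qquad\Vert yv\Vert_2\leq\Vert\ol v\Vert\,\Vert y\Vert_2,\qquad\ol{vy}=\kappa^{-1/2}y^*\ol v\ \text{ if $y$ has eigenvalue $\kappa$}.
\end{equation}
Indeed, (\ref{EqSph}) gives $\Vert yv\Vert_2^2=\sum_i(q_i^\pm a)^{-1}\varphi(y^*yv_iv_i^*)=\varphi(y^*y\,\ol v^*\ol v)$, and $\ol v^*\ol v$ lies in the centralizer. This proves the first two assertions, and the third is immediate.

Suppose that the row and column indices of a matrix $x$ carry levels $n(i)$ and weights $a_i$. We call $x$ \emph{homogeneous} if $x_{ij}\in e_{n(i)}\cN e_{n(j)}$ has eigenvalue $a_j/a_i$. Matrices of columns of sign $\pm$ are homogeneous, the row $i$ having weight $q_i^\mp$. The functional $x\mapsto\sum a_j\varphi(x_{jj})$ is a trace on homogeneous square matrices. Hence the norm
$$|x|=\Big(\sum_{i,j}a_j\Vert x_{ij}\Vert_2^2\Big)^{1/2}$$
satisfies $|x^*|=|x|$ and $|xyz|\leq\Vert x\Vert\,|y|\,\Vert z\Vert$ for homogeneous $x,y,z$. The bound for right multiplication by $z$ also holds for any row vector $y$. We write $1$ for identity matrices, whose diagonal entries are the relevant $e_n$.

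A matrix $S$ of columns of sign $\pm$, with base $n$, sources $n_j$ and weights $a_j$, is \emph{Gaussian} if its entries form a $\D$-valued circular family \cite{Sh99} whose only non-zero covariances are
$$E(S_{ij}^*xS_{ij})=d^{-1}q_i^\mp\,\varphi(e_nxe_n)e_{n_j},\qquad E(S_{ij}xS_{ij}^*)=d^{-1}a_j\,\varphi(e_{n_j}xe_{n_j})e_n.$$
These covariances are $G$-invariant, so by the Wick formula $\D$ and $S$ generate a system $\F(S)$. The conjugate of a Gaussian matrix is Gaussian. On the Fock space of $\cN*\F(S)$ one has $S_{ij}=\ell(S_{ij})+\ell(S_{ij}^*)^*$, the inequalities (\ref{EqRow}) hold with $q_l$ replaced by $a_l$, and $\Vert S_j\Vert\leq1+(a_j/d)^{1/2}$. For a column $v$ of weight $a$ in $\cN$, with the same sign and base as $S$, the covariances give
\begin{equation}\label{EqFree}
\Vert v^*S_j\Vert_2^2=(a/d)\Vert v\Vert_2^2.
\end{equation}

\section{Free unitary quantum groups as fundamental algebras}

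\subsection{The Haar state}

A \emph{frame} is a family of columns, closed under conjugation, in which the columns having a given sign and a given base are orthonormal. This means that $v^*w=0$ for $v\neq w$, and that $v^*v=e_{n'}$, where $n'$ is the source of $v$.

\begin{lemma}\label{LemFrame}
The $*$-distribution of the entries of a frame depends only on the signs, weights, bases and sources of its columns and on the involution given by conjugation. The same holds with $\D$ replaced by $\C$.
\end{lemma}

\begin{proof}
The adjoint of an entry is a multiple of an entry, so it suffices to determine the tensors $(\varphi(v^1_{i_1}\cdots v^r_{i_r}))_{i_1,\dots,i_r}$. Such a tensor is a fixed vector, so it is determined by its contractions along the non-crossing pairings. Contracting two adjacent columns $v,w$ gives a prescribed multiple of $\ol v^*w$, which is a prescribed element of $\D$. We conclude by induction on $r$.
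\end{proof}

\subsection{A decomposition over $\C^2$}

\begin{proposition}\label{PropAbsorb}
Let $N\geq2$, $Q\neq1$ and $\Lambda=\langle q_iq_j\rangle$. Then $(M,h)\simeq(M,h)*(\Gamma_\Lambda,\varphi_\Lambda)$.
\end{proposition}

\begin{proof}
Let $P\subset M$ be generated by the elements $u_{ij}^*u_{kl}$, and let $r=(u_{1j})_j$. Then $rr^*=1$, $p=r^*r\in M_N(P)$, and $M$ is generated by $P$ and the entries of $r$. Equip $M_{1+N}(M)$ with the functional $h(x_{00})+\sum q_jh(x_{jj})$. Let $\mathcal M$ and $\mathcal P$ be the corners of $M_{1+N}(M)$ and $M_{1+N}(P)$ cut by $1\oplus p$. Placed in row $0$, the partial isometry $r$ is an eigenoperator. It generates a copy of $M_2(\C)$ with diagonal $\C^2=\C1\oplus\C p$, and $\mathcal M=M_2(\C)\ot M$. We claim that
$$\mathcal M=\mathcal P*_{\C^2}M_2(\C).$$
By Lemma \ref{LemFrame} we may realize $u$ as $zu_0$, where $u_0$ is a copy of $u$ and $z$ is an invariant Haar unitary free from it. Then $r=zr_0$, and $P$ lies in the algebra of $u_0$. Consider a word in which $r$ or $r^*$ alternates with centered elements of $\mathcal P$. Two consecutive letters $z^{\pm1}$ with opposite exponents occur only in the subwords $z(r_0xr_0^*)z^*$ and $z^*xz$, where the middle factor is centered. The word is therefore centered, which proves the claim.

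The algebra $P$ is the von Neumann algebra of an infinite compact quantum group, so it is diffuse \cite[Section 2.3]{FT23}. The centralizer of $\mathcal P$ is then diffuse as well. Indeed, if $e$ were minimal in it, every eigenoperator of $e\mathcal Pe$ would be a multiple of a unitary and would have eigenvalue $1$, so that $e\mathcal Pe=\C e$ by almost periodicity. Cut each of $1$ and $p$ into three projections of equal mass in this centralizer. They span an algebra $A\simeq\C^3\oplus\C^3$, and
$$\mathcal M=\mathcal P*_A\big(M_2(\C)\ot L\big),\qquad L=\C^3*\C^3,$$
where the two copies of $\C^3$ sit in the two diagonal corners. By \cite{Dy93}, $L\simeq{\rm L}(\mathbb F_{4/3})$. All the interpolated free group factors, including $\LF$, are isomorphic \cite{OAI26}, so there is an isomorphism $L\to L*\LF$. Two trace-preserving embeddings of $\C^3$ in a ${\rm II}_1$ factor are unitarily conjugate. After conjugating by a diagonal unitary, we get an isomorphism $M_2(\C)\ot L\to M_2(\C)\ot(L*\LF)$ which is the identity on $A$. Taking the free product with $\mathcal P$ over $A$ and cutting by $1\oplus0$ gives $M\simeq M*\LF$.

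In particular the centralizer of $M$ is a ${\rm II}_1$ factor, because $\LF$ has trivial relative commutant in $M*\LF$ \cite{Ue11}. Let $\lambda<1$ be one of the numbers $(q_iq_j)^{\pm1}$. By polar decomposition, $M$ contains a non-zero partial isometry with eigenvalue $\lambda$. Cut it into pieces and move them by partial isometries of the centralizer. This produces a unital copy of $(M_2(\C),\omega_\lambda)$ in $M$, stable under $\sigma$. Both $M_2(\C)*\LF$ and $M_2(\C)*\Gamma_{\lambda^\Z}$ are isomorphic to $\Gamma_{\lambda^\Z}$, and the two resulting copies of $M_2(\C)$ are conjugate by a unitary of the centralizer. Hence
$$M\simeq M*_{M_2(\C)}(M_2(\C)*\LF)\simeq M*_{M_2(\C)}(M_2(\C)*\Gamma_{\lambda^\Z})=M*\Gamma_{\lambda^\Z}.$$
Apply this successively to the finitely many values of $\lambda$.
\end{proof}

\subsection{An inductive construction along a line}

From now on $Q$ satisfies the hypotheses of Theorem \ref{THMA}. Put $J=\{2,\dots,N-1\}$ and $\eps=d^{-1/2}$. The symbols $\lesssim$ and $O(\cdot)$ hide constants depending only on $N$ and $R$. We increase $d_0$ finitely many times, so that $\eps$ is as small as needed. For $d\geq3NR$, both $q_1$ and $q_N^{-1}$ lie in $[d/3,d]$.

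Give $u_{ij}$ the degree $n_j$, where $n_1=1$, $n_N=-1$ and $n_j=0$ for $j\in J$. This defines a Haar state preserving action of the circle on $M$, which commutes with the comultiplication viewed as a left action of $G$. The \emph{cover} $\Mt\subset M\ot\mathcal B(\ell^2(\Z))$ is generated by $\D$ and the entries of the unitary matrices
$$u^\pm_{[n]}=(u^\pm_{ij}\ot e_{n,n\pm n_j})_{ij},\qquad n\in\Z.$$
It is a system whose invariant elements are those of $\D$, and the columns of these matrices form a frame. The matrix $u^\pm_{[n]}$ has base $n$ and consists of:
\begin{itemize}
\item the \emph{middle columns} $V_n^\pm$, indexed by $J$, with source $n$ and weights in $[R^{-1},R]$;
\item a \emph{lower column} $D_n^\pm$, with source $n-1$ and weight in $[1/d,3/d]$;
\item an \emph{upper column} $T_n^\pm$, with source $n+1$ and weight in $[d/3,d]$.
\end{itemize}
One has $\ol{V_n^\pm}=V_n^\mp$ and $\ol{T_n^\pm}=D_{n+1}^\mp$. Let $\B_n$ be the subsystem generated by the $u^\pm_{[m]}$ with $m<n$. It contains $D_n^\pm$. Put $\A_n=\B_n\vee V_n^+$, so that
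$$\B_n\subset\A_n\subset\A_n\vee T_n^+\subset\B_{n+1}.$$
Each of these systems is generated by a frame. In the next two sections we fix $n$, drop it from the notation, and write $W^\pm=[V^\pm,D^\pm]$. This matrix is an isometry.

\section{The middle columns}

\noindent Let $S=S^+$ be a Gaussian matrix with the same sign, base, sources and weights as $V=V^+$, and put $S^-=\ol S$. On matrices whose columns have these weights, the norms $|\cdot|$ and $\Vert\cdot\Vert_2$ are equivalent up to constants depending on $R$. In particular conjugation preserves $|\cdot|$ up to such constants.

\subsection{Norm estimates}

\begin{lemma}\label{LemGap}
Let $\cN$ be a system. Consider one of the following two situations.
\begin{enumerate}
\item $X=V^\pm$, and $y\in\Mt*\cN$ is invariant and orthogonal to $\Ltwo(\Mt)$.
\item $X=S^\pm$, and $y\in\cN*\F(S)$ is invariant with $E(y)=0$.
\end{enumerate}
Then, for $l,m\in J$,
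\begin{equation}\label{EqGap}
\Vert X_l^*yX_m\Vert_2\lesssim\eps\Vert y\Vert_2.
\end{equation}
\end{lemma}

\begin{proof}
We take the sign $+$. By density we may assume that $y$ is a linear combination of reduced words, with polynomial letters from $\Mt$ in case (1). In that case $\ell$ acts on the first letter of $\Ltwo(\Mt)\ot_\D\cdots\ot_\D\Ltwo(\Mt)$. In both cases the assumption on $y$ ensures that $\ell(X_{il})^*(yX_{im})=z_iX_{im}$, where $z_i=\ell(X_{il})^*y$. Thus
$$X_l^*yX_m=\sum_i\ell(X_{il}^*)(yX_{im})+\sum_iz_iX_{im}.$$
By (\ref{EqRow}) and (\ref{EqConj}), the first sum has $2$-norm $\lesssim\eps\Vert y\Vert_2$. The adjoint of the first inequality in (\ref{EqRow}) gives $\sum q_i\Vert z_i\Vert_2^2\leq\Vert y\Vert_2^2/(d-1)$. The length grading is $G$-invariant, so $(z_i^*)_i$ transforms by $u$, and (\ref{EqSph}) lets us replace $q_i$ by $q_i^{-1}$ in this sum. Finally, since $X_m$ is homogeneous,
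$$q_m\Big\Vert\sum_iz_iX_{im}\Big\Vert_2^2\leq\Vert X_m\Vert^2\sum_iq_i^{-1}\Vert z_i\Vert_2^2\lesssim\eps^2\Vert y\Vert_2^2.\qedhere$$
\end{proof}

\noindent Let $\A$ be embedded in some system. A \emph{multiplier} of sign $\pm$ is a homogeneous matrix $\Theta$ with invariant entries, whose rows are indexed like the columns of $W^\pm$ and whose columns are indexed like those of $V^\pm$. For $\Theta$ of sign $\mp$, define a multiplier of sign $\pm$ by
$$K^\pm\Theta=(W^\pm)^*\,\ol{W^\mp\Theta}.$$

\begin{lemma}\label{LemK}
Let $\Theta$ be a multiplier of sign $\mp$. Let $\Theta_J$ be its block of rows indexed by $J$, and $\Theta_D$ its remaining row.
\begin{enumerate}
\item $\Vert\ol{W^\mp\Theta}\Vert\lesssim\Vert\Theta_J\Vert+\eps\Vert\Theta_D\Vert$.
\item If (\ref{EqGap}) holds with $X=V^\pm$ for the adjoints $y$ of the entries of $\Theta_J$, then $\Vert K^\pm\Theta\Vert_2\lesssim\eps\Vert\Theta\Vert_2$.
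\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Theta$ of sign $-$. Write $v_m$ for the $m$-th column of $u^+$, placed at the relevant level. The columns of $W^+$ are the $v_l$ with $l\in J\cup\{N\}$, and those of $W^-$ are the $\ol{v_m}$ with $m\in J\cup\{1\}$. By (\ref{EqConj}), the $j$-th column of $\ol{W^-\Theta}$ is $\sum_my_{mj}v_m$, where $y_{mj}=(q_j/q_m)^{1/2}\Theta_{mj}^*$. This gives (1).

Moreover $\Vert y_{mj}\Vert_2=\Vert\Theta_{mj}\Vert_2$ and $(K^+\Theta)_{lj}=\sum_mv_l^*y_{mj}v_m$. The terms with $l,m\in J$ are controlled by (\ref{EqGap}). For the others, suppose that $y$ has eigenvalue $\kappa$. Then $v_l^*yv_m$ has eigenvalue $\kappa q_m/q_l$, and its adjoint has $2$-norm at most $\Vert y^*\Vert_2$ by (\ref{EqConj}). Hence $\Vert v_l^*yv_m\Vert_2\leq(q_l/q_m)^{1/2}\Vert y\Vert_2$, which is $\lesssim\eps\Vert y\Vert_2$ when $l=N$ or $m=1$.
\end{proof}

\subsection{A state-preserving derivation}

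We work in $\A*\F(S)\subset\Mt*\F(S)$. Define multipliers by
$$\theta_0^\pm=(W^\pm)^*S^\pm,\qquad\theta_{r+1}^\pm=-K^\pm\theta_r^\mp.$$
Their entries are linear in the entries of $S$ and $S^*$, with coefficients in $\A$. By (\ref{EqFree}) and Lemmas \ref{LemGap} and \ref{LemK}, $\Vert\theta_r^\pm\Vert_2\leq(C\eps)^{r+1}$ with $C\lesssim1$.

Let $y$ be an invariant element which is linear in this sense and is supported between two given levels. On the Fock space over $\A$ we have $y=\ell(y)+\ell(y^*)^*$ and $\Vert\ell(y)\Vert^2=\Vert E_\A(y^*y)\Vert$. The element $E_\A(y^*y)$ is invariant, so it lies in $\D$. Therefore
\begin{equation}\label{EqLin}
\Vert y\Vert\leq\Vert y\Vert_2+\Vert y^*\Vert_2.
\end{equation}
It follows that $\Vert\theta_r^\pm\Vert\leq C_02^{-r}$, for a constant $C_0$ depending on $Q$. Put
$$\Theta^\pm=\sum_{r\geq0}\theta_r^\pm,\qquad L^\pm=W^\pm\Theta^\pm+\ol{W^\mp\Theta^\mp}.$$
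Then $\ol{L^+}=L^-$ and
\begin{equation}\label{EqTheta}
\Theta^\pm+K^\pm\Theta^\mp=(W^\pm)^*S^\pm,\qquad\text{that is,}\qquad(W^\pm)^*(S^\pm-L^\pm)=0.
\end{equation}
We have $\Vert\Theta^\pm\Vert_2\lesssim\eps$. So (\ref{EqLin}) gives $\Vert\Theta_J^\pm\Vert\lesssim\eps$ and $\Vert\Theta_D^\pm\Vert\lesssim1$. It also gives $\Vert(W^\pm)^*S^\pm\Vert\lesssim\eps$, by (\ref{EqFree}). Inserting these bounds in (\ref{EqTheta}) and using Lemma \ref{LemK}(1), we obtain
\begin{equation}\label{EqSmall}
\Vert\Theta^\pm\Vert\lesssim\eps,\qquad\Vert L^\pm\Vert\lesssim\eps.
\end{equation}
Let $c$ be the diagonal matrix with entries $c_j=\Vert S_j-L_j^+\Vert_2^2=1+O(\eps)$.

Consider the $*$-algebra of formal polynomials in the $e_m$, the entries of $S$, and the entries of the frame generating $\A$. Let $\partial$ be the $*$-derivation on it, with values in $\A*\F(S)$, given by
$$\partial V^\pm=S^\pm-L^\pm,\qquad\partial S^\pm=-V^\pm c,$$
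and vanishing on the $e_m$ and on the other columns. It sends each column to a column of the same kind. By (\ref{EqTheta}) it annihilates all the orthonormality relations of the frame.

\begin{lemma}\label{LemInv}
One has $\varphi\circ\partial=0$.
\end{lemma}

\begin{proof}
First consider a monomial $(S^\pm_{ij})^*b$, where $b$ involves no entry of $S$. As in Lemma \ref{LemFrame}, it suffices to contract the corresponding invariant tensor along non-crossing pairings. Since $\partial$ annihilates the orthonormality relations, we are reduced to showing that
$$\varphi\big((S_j^\pm)^*\partial v\big)=c_j\,\varphi\big((V_j^\pm)^*v\big)$$
for each column $v$ of sign $\pm$ in the frame. If $v$ is not a column of $V^\pm$, both sides vanish. They also vanish if $v=V^\pm_l$ with $l\neq j$, because $\partial v$ then involves only the $l$-th column of $S$. If $v=V_j^\pm$, the equality holds because $S_j^\pm-L_j^\pm$ is orthogonal to $L_j^\pm$, by (\ref{EqTheta}) and the fact that conjugation is antiunitary.

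The derivation preserves eigenvalues. So the KMS condition gives $\varphi(\partial(b_1sb_2))=0$ whenever $s$ is an entry of $S^\pm$ and $b_1,b_2$ involve no such entry.

Now let $y=b_0s_1b_1\cdots s_kb_k$ be a general monomial, and expand $\varphi(\partial y)$ by the Wick formula. In each term, either some $s_p$ has been differentiated, or some $b_i$ has been differentiated and the new letter is paired with some $s_p$. The letters other than $s_p$ form a non-crossing pairing $\pi$. Fix $p$ and $\pi$, and consider the region of $\pi$ containing $p$. Let $x_1$ and $x_2$ be the products of the $b_i$ of this region lying before and after $p$. The new letter must lie in this region. So the terms with given $(p,\pi)$ add up to $\varphi(\partial(x_1s_px_2))$, multiplied by scalars coming from the other pairs and regions. This is zero.
\end{proof}

\subsection{The flow}

\begin{proposition}\label{PropFlow}
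There is a one-parameter group $(\beta_t)$ of automorphisms of the system $\A*\F(S)$, trivial on $\B$, such that in $2$-norm
$$\tfrac{d}{dt}\beta_t(V^\pm)=\beta_t(S^\pm-L^\pm),\qquad\tfrac d{dt}\beta_t(S^\pm)=-\beta_t(V^\pm)c.$$
Moreover $\Vert\beta_{\pi/2}(V^\pm)-S^\pm\Vert\lesssim\eps$.
\end{proposition}

\begin{proof}
In this proof, except in the last paragraph, the constants $C$ may depend on $Q$ but not on $r$. Let $\X$ be the real Banach space of pairs $x=(V',S')$ of matrices over $\A*\F(S)$ of the same kind as $(V,S)$, and put $x_0=(V,S)$. We first extend our vector field to $\X$.

For a smooth odd function $f(t)=tf_0(t^2)$ and a homogeneous matrix $A$, put $f(A)=Af_0(A^*A)$. Then $\Vert f(A)\Vert\leq\Vert f\Vert_\infty$ and $|f(A)-f(A')|\leq\Vert f'\Vert_\infty|A-A'|$. This is the usual Lipschitz estimate in a tracial $2$-norm, applied to $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$. Take $f(t)=\sin(\pi t/2)$. Take also smooth odd functions $g_r$ with $|g_r'|\leq1$, $|g_r|\leq2C_02^{-r}$, and $g_r(t)=t$ for $|t|\leq C_02^{-r}$. For $x\in\X$ put $A^+=f([V',D^+])$ and $A^-=f([\ol{V'},D^-])$, and define
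$$\theta_0^\pm(x)=g_0\big((A^\pm)^*S'^\pm\big),\qquad\theta_{r+1}^\pm(x)=g_{r+1}\big(-(A^\pm)^*\,\ol{A^\mp\theta_r^\mp(x)}\big),$$
where $g_r$ is applied column by column. Put
$$F_r(x)=\Big(S'-\sum_{s\leq r}\big(A^+\theta_s^+(x)+\ol{A^-\theta_s^-(x)}\big),\ -V'c\Big).$$
Then $\Vert F_{r+1}-F_r\Vert\leq C2^{-r}$ on $\X$, and the limit $F$ satisfies $F(x_0)=(\partial V,\partial S)$.

Each $F_r$ is a fixed linear map plus a uniformly bounded smooth map. It has a global flow $\psi_t^r$, and for $|t|\leq1$ the trajectories starting near $x_0$ stay in a bounded set independent of $r$. Let $x,x'$ lie in this set. Left multiplication by $A^\pm$ or its adjoint, conjugation, and $g_r$ are all contractions for $\Vert\cdot\Vert_2$. Hence
$$\sum_\pm\Vert\theta^\pm_{r+1}(x)-\theta^\pm_{r+1}(x')\Vert_2\leq\sum_\pm\Vert\theta^\pm_r(x)-\theta^\pm_r(x')\Vert_2+C2^{-r}\Vert x-x'\Vert_2.$$
So the $\theta_r^\pm$ are uniformly Lipschitz, and $F_r$ is $C(r+1)$-Lipschitz for the $2$-norm. By Gronwall's lemma,
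$$\Vert\psi_t^{r+1}(x_0)-\psi_t^r(x_0)\Vert_2\leq C2^{-r}e^{C(r+1)|t|}.$$
For $|t|$ small, $\psi_t^r(x_0)$ therefore converges in $2$-norm to a bounded solution $x_t$ of $\dot x=F(x)$. The same estimate shows that bounded solutions are locally unique.

We now show that $(\B,x_t)$ has the same distribution as $(\B,x_0)$. Let $P$ be a polynomial as in Lemma \ref{LemInv}, viewed as a function on $\X$, and put $P_t=P\circ\psi_t^r$. Consider the maps which are limits of polynomial maps, uniformly together with their first derivatives on bounded sets. This class is closed under composition and under such limits. It contains $F_r$, by approximating $f_0$ and its analogues by polynomials. It then contains $\psi_t^r$, by the Euler scheme, and hence $P_t$. Lemma \ref{LemInv} thus gives $\varphi\big(dP_t(x_0)[F(x_0)]\big)=0$. Since $\psi_t^r$ is $e^{C(r+1)|t|}$-Lipschitz for the $2$-norm near $x_0$,
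$$\Big|\frac d{dt}\varphi\big(P(\psi_t^rx_0)\big)\Big|=\Big|\varphi\big(dP_t(x_0)[F_r(x_0)-F(x_0)]\big)\Big|\leq C_P\,2^{-r}e^{C(r+1)|t|}.$$
Letting $r\to\infty$ gives $\varphi(P(x_t))=\varphi(P(x_0))$ for small $t$.

So $x_0\mapsto x_t$ defines an embedding $\beta_t$ of the system $\A*\F(S)$ into itself, trivial on $\B$. Both $t\mapsto\beta_s(x_t)$ and $t\mapsto x_{s+t}$ are bounded solutions starting at $x_s$. Hence $\beta_s\beta_t=\beta_{s+t}$ for small $s,t$, and $\beta$ extends to a one-parameter group satisfying the stated equations.

Finally, by (\ref{EqSmall}), these equations read $\dot V=S+O(\eps)$ and $\dot S=-V+O(\eps)$ in operator norm, for both signs. Duhamel's formula on $[0,\pi/2]$ gives the last assertion.
\end{proof}

\subsection{Contraction}

We call an embedding $\iota:\A\to\cN$ \emph{split} if $\cN=\iota(\A)*_{\iota(\B)}\cN_0$ for some subsystem $\cN_0\supset\iota(\B)$. In that case extend $\iota$ to $\A*\F(S)\to\cN*\F(S)$. The restriction of $\iota\beta_t$ to $\A$ is again split, since
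\begin{equation}\label{EqSplit}
\cN*\F(S)=\iota(\A*\F(S))*_{\iota(\B)}\cN_0=\iota\beta_t(\A)*_{\iota(\B)}\big(\iota\beta_t(\F(S))*\cN_0\big).
\end{equation}

\begin{lemma}\label{LemSplit}
If $\A\subset\cN$ is split, then (\ref{EqGap}) holds with $X=V^\pm$ for every invariant $y\in\cN$ with $E(y)=0$.
\end{lemma}

\begin{proof}
Put $\widehat S=\beta_{-\pi/2}(S)$. By (\ref{EqSplit}), $\F(\widehat S)$ is a free factor of $\cN*\F(S)$, so Lemma \ref{LemGap}(2) applies to $\widehat S^\pm$. By Proposition \ref{PropFlow}, $\Vert V^\pm-\widehat S^\pm\Vert\lesssim\eps$ for both signs. Write
$$V_l^*yV_m-\widehat S_l^*y\widehat S_m=(V_l-\widehat S_l)^*yV_m+\widehat S_l^*y(V_m-\widehat S_m).$$
By (\ref{EqConj}), both terms have $2$-norm $\lesssim\eps\Vert y\Vert_2$. The other sign is symmetric.
\end{proof}

\noindent Given two embeddings $\iota,\iota'$, we write $\Delta x=\iota(x)-\iota'(x)$ and $\Vert\Delta D\Vert_2=\Vert\Delta D^+\Vert_2+\Vert\Delta D^-\Vert_2$.

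\begin{proposition}\label{PropContr}
Let $\iota,\iota':\A\to\cN$ be embeddings, with $\iota$ split. Extend them to $\A*\F(S)\to\cN*\F(S)$. Then
$$\Vert\Delta\beta_{\pi/2}(V)\Vert_2\leq\tfrac12\big(\Vert\Delta V\Vert_2+\Vert\Delta D\Vert_2\big).$$
\end{proposition}

\begin{proof}
In this proof $W$, $S$, $\Theta$ and $L$ denote their images under $\beta_t$, for $0\leq t\leq\pi/2$. Set
$$a(t)=\sum_\pm\big(|\Delta W^\pm|+|\Delta S^\pm|\big),\qquad b(t)=\sum_\pm\big(|\Delta((W^\pm)^*S^\pm)|+|\Delta((S^\pm)^*S^\pm)|\big).$$
Then $a(0)\lesssim\Vert\Delta V\Vert_2+\Vert\Delta D\Vert_2$. At time $0$ we have $\Delta S=0$, and $\Delta W^\pm$ is free from $S$. So (\ref{EqFree}) gives $b(0)\lesssim\eps a(0)$.

Subtract the two copies of (\ref{EqTheta}), and let $K^\pm$ refer to the first embedding. We get
$$\Delta\Theta^\pm+K^\pm\Delta\Theta^\mp=\Delta\big((W^\pm)^*S^\pm\big)-(\Delta W^\pm)^*\,\ol{\iota'(W^\mp\Theta^\mp)}-\iota(W^\pm)^*\,\ol{(\Delta W^\mp)\iota'(\Theta^\mp)}.$$
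By (\ref{EqSmall}) and Lemma \ref{LemK}(1), the last two terms have $|\cdot|$-norm $\lesssim\eps a$. The entries of $\Delta\Theta^\mp$ are invariant and centered. So (\ref{EqSplit}) and Lemmas \ref{LemSplit} and \ref{LemK}(2) give $|K^\pm\Delta\Theta^\mp|\lesssim\eps|\Delta\Theta^\mp|$. Hence $|\Delta\Theta^\pm|\lesssim b+\eps a$, and then, by (\ref{EqSmall}),
\begin{equation}\label{EqDL}
|\Delta L^\pm|\lesssim b+\eps a.
\end{equation}
For either sign we have $\dot V=S-L$, $\dot S=-Vc$ and $\dot D=0$. Using $V^*V=1$ and $D^*V=0$, we find
$$\tfrac d{dt}(V^*S)=S^*S-L^*S-c,\qquad\tfrac d{dt}(D^*S)=0,\qquad\tfrac d{dt}(S^*S)=-cV^*S-S^*Vc.$$
Moreover $|\Delta(L^*S)|\lesssim|\Delta L|+\eps a$. With (\ref{EqDL}), this gives $\dot a\lesssim a+b$ and $\dot b\lesssim b+\eps a$. By Gronwall's lemma, $a\lesssim a(0)$ and then $b\lesssim\eps a(0)$ on $[0,\pi/2]$. Therefore, in $2$-norm,
$$\Delta\dot V=\Delta S+O(\eps a(0)),\qquad\Delta\dot S=-\Delta V+O(\eps a(0)),\qquad\Delta S(0)=0.$$
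So $\Delta V(t)=\cos(t)\Delta V(0)+O(\eps a(0))$. Take $t=\pi/2$ and $\eps$ small.
\end{proof}

\subsection{Free complementation}

\begin{proposition}\label{PropMiddle}
Let $\F$ be the free product of countably many copies of $\F(S)$. There is an isomorphism $\A*\F\simeq\B*\F$ which is the identity on $\B$. Extend any two embeddings $\B\to\cN$ to embeddings $\A\to\cN*\F$ by means of this isomorphism. Then $\Vert\Delta V\Vert_2\leq\Vert\Delta D\Vert_2$.
\end{proposition}

\begin{proof}
Let $\widetilde S^{(1)},\widetilde S^{(2)},\dots$ be the free Gaussian matrices in $\A*\F$, and put $V^{(0)}=V$. Inductively, $\B$, $V^{(k-1)}$ and $\widetilde S^{(k)}$ generate a copy of $\A*\F(S)$, and we define
$$(V^{(k)},S^{(k)})=\beta_{-\pi/2}(V^{(k-1)},\widetilde S^{(k)}).$$
For each $k$, the system $\A^{(k)}=\B\vee V^{(k)}$ is a copy of $\A$. The systems $\A^{(k)}$, $\F(S^{(1)}),\dots,\F(S^{(k)})$ and $\F(\widetilde S^{(m)})$ for $m>k$ are free and generate $\A*\F$. In particular $\B$ and all the $\F(S^{(k)})$ are free. We show that they generate.

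The matrix $V$ is obtained from $V^{(k)}$ by running the flow for time $\pi/2$ with the noises $S^{(k)},\dots,S^{(1)}$ in turn. Let $\A'$ be a second copy of $\A$, and do the same starting from $\A'$, inside
$$(\A^{(k)}*_\B\A')*\F(S^{(k)})*\dots*\F(S^{(1)}).$$
Here $\Delta D=0$, and the first embedding is split at each step by (\ref{EqSplit}). By Proposition \ref{PropContr}, the resulting matrix $V'$ satisfies $\Vert V-V'\Vert_2\lesssim2^{-k}$. Apply the conditional expectation onto $\A^{(k)}\vee S^{(1)}\vee\dots\vee S^{(k)}$. It fixes $V$, and by freeness it sends $V'$ into $\B\vee S^{(1)}\vee\dots\vee S^{(k)}$. Hence $V$ lies in the algebra generated by $\B$ and the $S^{(m)}$. In the same way $V^{(k)}$ lies in the algebra generated by $\B$ and the $S^{(m)}$ with $m>k$. The $\widetilde S^{(k)}$ are then in the algebra generated by $\B$ and the $S^{(m)}$ too. This gives the isomorphism.

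The same argument gives $\B\vee\{S^{(m)}:m>k\}=\A^{(k)}\vee\{\widetilde S^{(m)}:m>k\}$. Given two embeddings $\B\to\cN$, both images of $\A^{(k)}$ are therefore split in $\cN\vee\{S^{(m)}:m>k\}$, and $S^{(k)}$ is free from this system. Proposition \ref{PropContr} yields
$$\Vert\Delta V^{(k-1)}\Vert_2\leq\tfrac12\big(\Vert\Delta V^{(k)}\Vert_2+\Vert\Delta D\Vert_2\big).$$
These quantities are bounded, so $\Vert\Delta V\Vert_2\leq\Vert\Delta D\Vert_2$.
\end{proof}

\section{The upper columns}

\noindent Let $(\cC,T,W)$ be either $(\A,T^+,W^+)$ or $(\A\vee T^+,T^-,W^-)$. The matrix $U=[W,T]$ is unitary. Let $Z$ be a Gaussian matrix with the same sign, base, sources and weights as $U$.

\begin{proposition}\label{PropUpper}
There are a system $\G$ and an isomorphism $(\cC\vee T)*\G\simeq\cC*\F(Z)$ which is the identity on $\cC$. Extend any two embeddings $\cC\to\cN$ to embeddings $\cC\vee T\to\cN*\F(Z)$ by means of this isomorphism. Then $\Vert\Delta T\Vert_2\lesssim\eps\Vert\Delta W\Vert_2$.
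\end{proposition}

\begin{proof}
We write the proof for the sign $+$, working in $(\cC\vee T)*\F(Z)$. The entries of $X=Z^*U$ are invariant. For $x\in\cC\vee T$, the covariances of $Z$ and the KMS condition give
$$E_{\cC\vee T}(X_{jl}xX_{j'l'}^*)=\delta_{jj'}\delta_{ll'}\frac{q_l}d\varphi(xe_{n+n_l})e_{n+n_j},\qquad
E_{\cC\vee T}(X_{jl}^*xX_{j'l'})=\delta_{jj'}\delta_{ll'}\frac{q_j}d\varphi(xe_{n+n_j})e_{n+n_l}.$$
These covariances lie in $\D$ and depend only on $E(x)$. By \cite{Sh99}, the entries of $X$ are free from $\cC\vee T$ over $\D$. For the same reason, in the tracial algebra of homogeneous matrices of this shape, $X$ is a circular element which is $*$-free from the diagonal projections.

By \cite{Vo90}, the polar part $Y$ of $X$ is a Haar unitary $*$-free from these projections. Hence the polar part $U_0=[W_0,T_0]$ of $Z$ is unitary, and
$$X=(Z^*Z)^{1/2}Y,\qquad Y=U_0^*U=[Y_W,Y_T].$$
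The matrix $W_0^*W$ is the corner of $Y$ cut by the projection onto the indices of $W$. This projection has normalized trace $t=(d-q_1)/d\lesssim\eps^2$. Two free projections of trace $t\leq\frac12$ have a product of norm $2\sqrt{t(1-t)}$. So $\Vert W_0^*W\Vert\leq\frac12$ when $\eps$ is small.

Define
$$\rho(W,W_0)=1-(W_0-W)(1-W^*W_0)^{-1}(W_0-W)^*.$$
With $B=1-W^*W_0$, we have $(W_0-W)^*W_0=B$ and $(W_0-W)^*(W_0-W)=B+B^*$. So $\rho(W,W_0)$ is unitary and sends $W_0$ to $W$. Put $T'=\rho(W,W_0)T_0$. This column lies in $\cC*\F(Z)$, and $[W,T']$ is unitary. Thus $T'=Tw$, where $w=T^*T'$ is an invariant unitary in the centralizer of the corner at level $n+1$.

The column $T'$ is orthonormal to $W$. Its conjugate $w^*\ol T$ is an isometry, and no column of the frame of $\cC$ has the same sign and base as this conjugate. By Lemma \ref{LemFrame}, $\cC\vee T'\simeq\cC\vee T$ over $\cC$.

Let $\G\subset\cC*\F(Z)$ be generated by $\D$ and the entries of $Z^*Z$ and of $Y_W=U_0^*W$. The unitary
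$$U_0^*[W,T']=U_0^*\rho(W,W_0)U_0=\rho(Y_W,U_0^*W_0)$$
is a function of $Y_W$ alone, since $U_0^*W_0$ is a constant matrix. Call its last column $Y'$. It follows that $U_0$, and hence $Z$, lies in $\cC\vee T'\vee\G$. So $\cC\vee T'$ and $\G$ generate $\cC*\F(Z)$.

It remains to show that they are free. We have $w=Y_T^*Y'$, so $w$ and $\G$ both lie in the algebra of $X$, which is free from $\cC\vee T$. It therefore suffices to show that $w$ is free from $\G$. Let $z$ be a Haar unitary at level $n+1$, free from $X$. The covariances show that $X\,{\rm diag}(1,z)$ has the same distribution as $X$. This substitution fixes $Z^*Z=XX^*$ and $Y_W$, and it replaces $w$ by $z^*w$. Since $z^*w$ is free from the algebra of $X$, the claim follows.

Finally, for two embeddings of $\cC$, the bound $\Vert W^*W_0\Vert\leq\frac12$ holds for both. So $|\Delta T'|\leq|\Delta\rho(W,W_0)|\lesssim|\Delta W|\lesssim\Vert\Delta W\Vert_2$. The weight of $T'$ is at least $d/3$, so $\Vert\Delta T'\Vert_2\lesssim\eps\Vert\Delta W\Vert_2$.
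\end{proof}

\section{The von Neumann algebra of a free unitary quantum group}

\begin{theorem}\label{THMFreeFactor}
Under the hypotheses of Theorem \ref{THMA}, there is a von Neumann algebra $M'$ with a faithful normal state such that $M*M'\simeq\Gamma_\Lambda$.
\end{theorem}

\begin{proof}
Combine Proposition \ref{PropMiddle} with the two cases of Proposition \ref{PropUpper}. We obtain isomorphisms
\begin{equation}\label{EqLevel}
\B_{n+1}*\G_n\simeq\B_n*\F_n
\end{equation}
which are the identity on $\B_n$. Here $\F_n$ is generated by countably many free Gaussian matrices like $V_n^+$, one like $u^+_{[n]}$ and one like $u^-_{[n]}$. We perform the construction at level $0$ and translate it to the other levels. Extend two embeddings $\B_n\to\cN$ to $\B_{n+1}\to\cN*\F_n$ through (\ref{EqLevel}). Since $D_{n+1}^\mp=\ol{T_n^\pm}$, the two propositions give, for $\eps$ small,
\begin{equation}\label{EqStep}
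\Vert\Delta V_n\Vert_2\leq\Vert\Delta D_n\Vert_2,\qquad\Vert\Delta D_{n+1}\Vert_2\leq\tfrac12\Vert\Delta D_n\Vert_2.
\end{equation}

Let $\mathcal K=\Mt*(*_n\G_n)$, and view $\F_n$ inside $\B_{n+1}\vee\G_n\subset\mathcal K$. For $m\leq n$, iterating (\ref{EqLevel}) gives
$$\B_{n+1}*\G_m*\dots*\G_n=\B_m*\F_m*\dots*\F_n.$$
In particular the $\F_n$ are free. We claim that they generate $\mathcal K$.

Let $\B_m'$ be a copy of $\B_m$, free from $\B_m*\F_m*\dots*\F_n$. Apply (\ref{EqLevel}) repeatedly to $\B_m'$, with the same $\F_m,\dots,\F_n$. By (\ref{EqStep}), the resulting copies of $V_n^\pm$ and $D_n^\pm$ are within $4\cdot2^{m-n}$ of the original ones in $2$-norm. The conditional expectation onto $\B_m*\F_m*\dots*\F_n$ fixes the original ones and sends the copies into $\F_m\vee\dots\vee\F_n$. Letting $m\to-\infty$, we see that all the $V_n^\pm$ and $D_n^\pm$ lie in $\bigvee_k\F_k$. So do the upper columns, which are conjugates of lower ones. Thus $\Mt\subset\bigvee_k\F_k$, and then $\G_n\subset\B_n\vee\F_n\subset\bigvee_k\F_k$. We have shown that
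$$\Mt*(*_n\G_n)=*_n\F_n,$$
compatibly with the translation of levels.

Now take the fixed points of the translation. On them $E$ restricts to a state. The fixed-point algebra of $\Mt$ is $M$. Let $M'$ be that of $*_n\G_n$. For $x\in e_0\mathcal Ke_k$, the sum of the translates of $x$ is a fixed element whose $(0,k)$ corner is $x$. This correspondence is multiplicative, and such sums generate the fixed-point algebra. Consequently the fixed-point algebra of $\mathcal K$ is generated by $M$ and $M'$, which are free.

For the same reason it is generated by the sums of the translates of the Gaussian entries of $\F_0$. By the Wick formula these form a countable free family of generalized circular elements, with eigenvalues $(q_iq_j)^{\pm1}$, and every pair $(i,j)$ occurs. They generate $\Gamma_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THMA}]
We use the Eilenberg swindle. By Theorem \ref{THMFreeFactor},
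$$\Gamma_\Lambda\simeq\Gamma_\Lambda^{*\infty}\simeq(M*M')^{*\infty}\simeq M*(M*M')^{*\infty}\simeq M*\Gamma_\Lambda.$$
By Proposition \ref{PropAbsorb}, the last algebra is isomorphic to $M$. All these isomorphisms preserve the states.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CORB}]
(1) This follows from Theorem \ref{THMA} and the equality $Sd(\Gamma_\Lambda)=\Lambda$.

(2) Let $\mu_1,\dots,\mu_r>1$ generate $\Lambda$. As middle eigenvalues take $\mu_1^{\pm1},\dots,\mu_r^{\pm1}$, completed by $N-2r-2\geq1$ eigenvalues equal to $1$. Put $q_1=q_N^{-1}=\mu_1^s$. Then $\Tr(Q)=\Tr(Q^{-1})$, the products $q_iq_j$ generate $\Lambda$, and Theorem \ref{THMA} applies when the integer $s$ is large.
\end{proof}

\begin{thebibliography}{VDW96}

\bibitem[Ba97]{Ba97} T. Banica, \emph{Le groupe quantique compact libre $U(n)$}, Comm. Math. Phys. 190 (1997).

\bibitem[BEHY]{BEHY} M. Brannan, F. Elzinga, S. J. Harris and M. Yamashita, \emph{Crossed product equivalence of quantum automorphism groups of finite dimensional C*-algebras}, arXiv:2202.04714.

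\bibitem[BK16]{BK16} M. Brannan and K. Kirkpatrick, \emph{Quantum groups and generalized circular elements}, Pacific J. Math. 282 (2016).

\bibitem[BV18]{BV18} M. Brannan and R. Vergnioux, \emph{Orthogonal free quantum group factors are strongly $1$-bounded}, Adv. Math. 329 (2018).

\bibitem[Ca21]{Ca21} M. Caspers, \emph{Gradient forms and strong solidity of free quantum groups}, Math. Ann. 379 (2021).

\bibitem[DI16]{DI16} Y. Dabrowski and A. Ioana, \emph{Unbounded derivations, free dilations, and indecomposability results for ${\rm II}_1$ factors}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[DC09]{DC09} K. De Commer, \emph{A note on the von Neumann algebra underlying some universal compact quantum groups}, Banach J. Math. Anal. 3 (2009).

\bibitem[DFY14]{DFY14} K. De Commer, A. Freslon and M. Yamashita, \emph{CCAP for universal discrete quantum groups}, with an appendix by S. Vaes, Comm. Math. Phys. 331 (2014).

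\bibitem[Dy93]{Dy93} K. Dykema, \emph{Free products of hyperfinite von Neumann algebras and free dimension}, Duke Math. J. 69 (1993).

\bibitem[FF14]{FF14} P. Fima and A. Freslon, \emph{Graphs of quantum groups and K-amenability}, Adv. Math. 260 (2014).

\bibitem[FT23]{FT23} P. Fima and A. Troupel, \emph{Operator algebras of free wreath products}, arXiv:2302.01130.

\bibitem[GS09]{GS09} A. Guionnet and D. Shlyakhtenko, \emph{Free diffusions and matrix models with strictly convex interaction}, Geom. Funct. Anal. 18 (2009).

\bibitem[GS14]{GS14} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. 197 (2014).

\bibitem[Is15]{Is15} Y. Isono, \emph{Examples of factors which have no Cartan subalgebras}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[MS21]{MS21} O. Mangoubi and A. Smith, \emph{Mixing of Hamiltonian Monte Carlo on strongly log-concave distributions: continuous dynamics}, Ann. Appl. Probab. 31 (2021).

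\bibitem[Ne15]{Ne15} B. Nelson, \emph{Free monotone transport without a trace}, Comm. Math. Phys. 334 (2015).

\bibitem[OAI26]{OAI26} OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026.

\bibitem[PW96]{PW96} J. Propp and D. Wilson, \emph{Exact sampling with coupled Markov chains and applications to statistical mechanics}, Random Structures Algorithms 9 (1996).

\bibitem[Sh97]{Sh97} D. Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. 177 (1997).

\bibitem[Sh99]{Sh99} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

\bibitem[Sh26]{Sh26} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras: free complementation in free group factors}, arXiv:2610.19590.

\bibitem[Ue11]{Ue11} Y. Ueda, \emph{Factoriality, type classification and fullness for free product von Neumann algebras}, Adv. Math. 228 (2011).

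\bibitem[VDW96]{VDW96} A. Van Daele and S. Wang, \emph{Universal quantum groups}, Internat. J. Math. 7 (1996).

\bibitem[Vo90]{Vo90} D. Voiculescu, \emph{Circular and semicircular systems and free product factors}, Progr. Math. 92, Birkh\"auser, 1990.

\bibitem[Wa95]{Wa95} S. Wang, \emph{Free products of compact quantum groups}, Comm. Math. Phys. 167 (1995).

\bibitem[Wo87]{Wo87} S. L. Woronowicz, \emph{Compact matrix pseudogroups}, Comm. Math. Phys. 111 (1987).

\end{thebibliography}
\end{document}
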